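\documentclass[twoside,11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{MainTheoremA}{Theorem A}
\newtheorem*{MainTheoremB}{Theorem B}
\newtheorem*{MainTheoremC}{Theorem C}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Construction}[Theorem]{Construction}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\maxdeg}{maxdeg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\coker}{coker}
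\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mc}{\mathcal}
\newcommand{\p}{\mathfrak p}
\newcommand{\z}{\mathfrak z}

\begin{document}

\title{Normal counterexamples to the Eisenbud--Goto conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mantero, McCullough and Miller showed that the counterexamples to the Eisenbud--Goto conjecture coming from Rees-like algebras can be regular in high codimension, but that these algebras are never normal. We show that the conjecture fails for projectively normal varieties, over every algebraically closed field. For all $e,g\ge 2$ we construct varieties of codimension $e$ whose coordinate rings satisfy Serre's conditions $(R_{e-1})$ and $(S_g)$, and whose ideals need a generator of degree doubly exponential in a power of the degree of the variety. In codimension three the coordinate ring can be made factorial. We also construct, in every dimension at least four, projectively normal varieties which are smooth outside a surface and whose regularity grows at least quadratically with the degree. In characteristic zero, such growth is impossible with a singular locus of smaller dimension. All of the examples come from the cohomology of vector bundles on products of elliptic curves.
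\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a nondegenerate projective variety over an algebraically closed field $k$. Eisenbud and Goto \cite{EG} conjectured that its Castelnuovo--Mumford regularity satisfies
\begin{equation}\label{eq:EG}
\reg X\le \deg X-\codim X+1.
\end{equation}
The inequality holds for arithmetically Cohen--Macaulay varieties \cite{EG} and for curves \cite{GLP}. In characteristic zero it holds for smooth surfaces \cite{Laz}, and for projectively normal varieties that are smooth \cite{KP} or have isolated $\mathbb Q$-Gorenstein singularities \cite{MPS}. In general it is false. Using Rees-like algebras $S[It,t^2]$, McCullough and Peeva \cite{MP} proved that no polynomial in $\deg X$ bounds $\reg X$.

Mantero, McCullough and Miller \cite[Theorems A and B]{MMM} determined how singular these examples are. After a suitable standardization, the singular locus has codimension $\operatorname{ht}(I)$. They also proved that a Rees-like algebra is never normal, and that it fails $(S_2)$ whenever it satisfies $(R_1)$ \cite[Section 5]{MMM}. Further counterexamples appear in \cite{CCMPV}, in work of Choe \cite{Choe} for each dimension at least three and codimension at least two, and in work of Han and Kwak \cite{HK} for surfaces. McCullough \cite{Mc}, again with Rees-like algebras, reached regularity $2^{2^{c\deg X}}$. To our knowledge, no normal counterexample has been found. Projectively normal varieties are one of the classes for which McCullough and Peeva \cite[12.6]{MP2} suggest that \eqref{eq:EG} may still hold, and Moraga, Park and Song \cite{MPS} ask which class of mild singularities separates the varieties satisfying \eqref{eq:EG} from the rest.

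We settle the projectively normal case in the negative. In fact, no fixed pair of Serre conditions forces even a singly exponential bound. Write $\maxdeg X$ for the largest degree of a minimal generator of the ideal of $X$, so that $\reg X\ge\maxdeg X$.

\begin{MainTheoremA}$($Theorem~\ref{thm:main}$)$
Fix integers $e,g\ge 2$. For every large even $n$ there is a nondegenerate projective variety $X_n$ of codimension $e$ whose homogeneous coordinate ring satisfies $(R_{e-1})$ and $(S_g)$, and for which
\[
n\le \deg X_n=O(n^{2eg})\qquad\text{and}\qquad \maxdeg X_n\ge 2^{2^{n-5}}.
\]
In particular, $X_n$ is projectively normal. If $e\ge3$, then $\codim_{X_n}(\Sing X_n)=e$.
\end{MainTheoremA}

Thus $\reg X_n\ge 2^{2^{(\deg X_n)^\varepsilon}}$ for any $0<\varepsilon<1/(2eg)$ and large $n$. The non-normal examples of \cite{Mc} have growth of the same shape, with a better exponent. Unique factorization does not restore the conjecture either.

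\begin{MainTheoremB}$($Theorem~\ref{thm:UFD}$)$
Fix $g\ge2$. For every large even $n$ there is a nondegenerate projective variety $X_n$ of codimension $3$ whose homogeneous coordinate ring is factorial and satisfies $(R_6)$ and $(S_g)$, and for which $n/2\le\deg X_n=O(n^{6g})$ and $\maxdeg X_n\ge 2^{2^{n-5}}$.
\end{MainTheoremB}

One can also measure the singular locus by its dimension. Here we find the exact point at which superlinear growth begins.

\begin{MainTheoremC}$($Theorem~\ref{thm:surface}, Corollary~\ref{cor:curve}, Proposition~\ref{prop:sharp}$)$
For every $N\ge4$ there is a sequence of nondegenerate projectively normal $N$-folds $X$ in a fixed projective space, each smooth outside a surface, with $\deg X\to\infty$ and $\maxdeg X\ge c\,(\deg X)^2$ for a constant $c>0$. The same holds for every $N\ge3$ with normal $N$-folds that are smooth outside a curve.

In characteristic zero, neither the surface nor the curve can be replaced by a set of smaller dimension.
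\end{MainTheoremC}

Example~\ref{ex:explicit} is an explicit projectively normal fourfold in $\PP^{17}$ violating \eqref{eq:EG}. We do not decide \eqref{eq:EG} for smooth varieties or for varieties with isolated singularities. In characteristic zero these obey a bound linear in the degree for each codimension (Proposition~\ref{prop:sharp}), so they cannot show the growth found here.

The constructions use neither Rees-like algebras nor Mayr--Meyer ideals. They rest on Mumford's index theorem \cite[\S16]{Mum}, or on elementary cases of it: a nondegenerate line bundle on an abelian variety has only one nonzero cohomology group. The Euler characteristic then tells us where the first section appears, and a greedy Egyptian fraction in the style of Sylvester makes it appear very late. Replacing an elliptic curve $E$ by $E^g$ removes the cohomology in degrees $1,\dots,g-1$, which gives depth. Eisenbud and Schreyer \cite{ES} use the K\"unneth formula in a similar way, on products of projective spaces. Ideals whose syzygies of high degree occur late in the resolution were constructed by Ullery \cite{Ul}; for our purposes the ranks of the earlier syzygies must also be small. We pass from modules to prime ideals by generic determinantal constructions, in the tradition of Bourbaki sequences (see \cite{EvG}).

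Section~\ref{sec:surface} proves Theorem C and shows the mechanism in its simplest form. Section~\ref{sec:module} constructs the modules from which Theorems A and B are derived in Sections~\ref{sec:main} and~\ref{sec:UFD}.

\section{Counterexamples from abelian surfaces}\label{sec:surface}

The following conventions are in force in all sections. The field $k$ is algebraically closed, of any characteristic unless stated otherwise. Varieties are integral, and $\reg X$ is the regularity of the homogeneous ideal $I_X$. A variety is projectively normal if its homogeneous coordinate ring is normal. For a finitely generated graded module $M$, we write $\maxdeg M$ for the largest degree of a minimal generator. We often use that $\maxdeg M\ge\maxdeg M'$ when $M'$ is a graded quotient of $M$. We fix an elliptic curve $E$ with origin $o$, write $\OO_E(d)=\OO_E(d\cdot o)$, and let $\Delta\subset E\times E$ be the diagonal.

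In this section $\tau>1$ is an integer all of whose prime factors are congruent to $1$ modulo $3$. Let $B=E\times E$ and $L=\OO_E(3)\boxtimes\OO_E(3)$. The section ring of $L$ is the Segre product of the coordinate rings of two plane cubics, so it is generated in degree one. Choose a smooth connected curve $C\in|\OO_E(\tau)\boxtimes\OO_E(\tau)|$, and set
\[
Y=\{(p,q)\in B\times B\mid p-q\in C\}.
\]
This divisor is a smooth threefold, isomorphic to $C\times B$.

\begin{Lemma}\label{lem:index}
For all integers $a,b$, the line bundle $(L^a\boxtimes L^b)(-Y)$ on $B\times B$ has $H^1=0$. It has $H^0\ne0$ if and only if
\begin{equation}\label{eq:ample}
3a>\tau,\qquad 3b>\tau,\qquad (3a-\tau)(3b-\tau)>\tau^2 .
\end{equation}
\end{Lemma}

\begin{proof}
After reordering the four factors of $E^4$, the bundle is $\mc N\boxtimes\mc N$, where $\mc N=(\OO_E(3a)\boxtimes\OO_E(3b))(-\tau\Delta)$. The degrees of $\mc N$ on the two rulings of $E\times E$ are $3a-\tau$ and $3b-\tau$, and
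\[
\tfrac12\,\mc N^2=(3a-\tau)(3b-\tau)-\tau^2 .
\]
If \eqref{eq:ample} holds, then $\mc N$ is ample on the abelian surface $E\times E$, so $H^0(\mc N)\ne0$ and $H^1(\mc N)=0$.

Conversely, suppose $H^0(\mc N)\ne0$. Then $\mc N$ is nef, so the inequalities \eqref{eq:ample} hold weakly. Both $3a-\tau$ and $3b-\tau$ are congruent to $2$ modulo $3$, while every positive divisor of $\tau^2$ is congruent to $1$. Hence all three inequalities are strict. In particular $H^0(\mc N)\otimes H^1(\mc N)=0$ in every case, and the K\"unneth formula gives both assertions.
\end{proof}

\begin{Construction}\label{con:surface}
For $s\ge0$, consider the line bundles
\[
\mc L_1=(L\boxtimes\OO_B)|_Y\boxtimes\OO_{\PP^s},\qquad \mc L_2=(L\boxtimes L)|_Y\boxtimes\OO_{\PP^s}(1)
\]
on $Y\times\PP^s$. Let $R=\bigoplus_{a,b\ge0}R_{a,b}$, where $R_{a,b}=H^0(Y\times\PP^s,\mc L_1^a\otimes\mc L_2^b)$ is placed in degree $a+b$. Set $X=\Proj R$.
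\end{Construction}

\begin{Theorem}\label{thm:surface}
The ring $R$ is a standard graded normal domain. The variety $X\subset\PP^{81s+89}$ is nondegenerate, has dimension $s+4$, and is smooth outside a closed subvariety isomorphic to $B$. There is a constant $\kappa>0$, depending only on $s$, such that
\[
\deg X=\kappa\tau\qquad\text{and}\qquad \maxdeg X>\tau^2/6 .
\]
\end{Theorem}

\begin{proof}
The ring $R$ consists of the regular functions on the total space of $\mc L_1^{-1}\oplus\mc L_2^{-1}$, which is a smooth variety. So $R$ is a normal domain. Let $R'$ be the bigraded ring with
\[
R'_{a,b}=H^0(L^{a+b})\otimes H^0(L^b)\otimes H^0(\OO_{\PP^s}(b)).
\]
It is generated by $R'_{1,0}$ and $R'_{0,1}$, of dimensions $9$ and $81(s+1)$. By Lemma~\ref{lem:index}, restriction $R'\to R$ is surjective, and its kernel $K$ has components
\[
K_{a,b}=H^0\big((L^{a+b}\boxtimes L^b)(-Y)\big)\otimes H^0(\OO_{\PP^s}(b)).
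\]
Put $b_0=(\tau+2)/3\ge3$. By the same lemma, $K_{a,b}=0$ for $b<b_0$, and $K_{a,b_0}\neq0$ exactly when $a+b_0>\tau^2/6+\tau/3$. The first nonzero $K_{a,b_0}$ therefore consists of minimal generators of $K$. Since $K$ vanishes in degree one, $R$ and $R'$ are quotients of the same polynomial ring in $81s+90$ variables, $X$ is nondegenerate, and $K$ is a quotient of $I_X$. Hence $\maxdeg X>\tau^2/6$.

The ring $R$ is also the section ring of the globally generated bundle $\OO(1)$ on $\PP(\mc L_1\oplus\mc L_2)$, whose top self-intersection is $\sum_i\mc L_1^i\cdot\mc L_2^{s+3-i}$. Let $h_1,h_2$ be the two pullbacks of $L$ to $Y$. Then $h_1^3=h_2^3=0$ and
\[
h_1^2h_2=h_1h_2^2=(L^2)(L\cdot C)=108\tau .
\]
So the top self-intersection is $\kappa\tau$, with $\kappa>0$ depending only on $s$. This gives the dimension and the degree of $X$.

For $0\ne f\in R_{0,1}$, the open set $V_f=\{f\ne0\}\subset Y\times\PP^s$ is affine, since $\mc L_2$ is ample. The degree zero part of $R_f$ is $\bigoplus_{a\ge0}H^0(V_f,\mc L_1^a)$. This is the coordinate ring of a line bundle over $V_f$, so it is regular. Thus $X$ is smooth outside $\Proj\bigoplus_aR_{a,0}=B$.
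\end{proof}

\begin{Corollary}\label{cor:curve}
A general hyperplane section $X'$ of $X$ is a nondegenerate normal variety of dimension $s+3$ which is smooth outside a curve. It satisfies $\deg X'=\kappa\tau$ and $\maxdeg X'>\tau^2/6$.
\end{Corollary}

\begin{proof}
The geometric statements follow from Bertini's theorems \cite{Fl}. Since $R$ has depth at least two, its quotient by a general linear form is the homogeneous coordinate ring of $X'$. The graded Betti numbers are therefore unchanged.
\end{proof}

\begin{Example}\label{ex:explicit}
Take $s=0$ and replace $\mc L_2$ by $(\OO_B\boxtimes L)|_Y$. Geometrically, we place two copies of $B\subset\PP^8$ in complementary subspaces of $\PP^{17}$, and $X$ is the union of the lines joining $p$ to $q$ for $p-q\in C$. The first two paragraphs of the proof of Theorem~\ref{thm:surface} apply with $K_{a,b}=H^0((L^a\boxtimes L^b)(-Y))$. They show that $X$ is a projectively normal fourfold of degree $216\tau$. For the prime $\tau=1297$ we have $b_0=433$, and the first nonzero $K_{a,433}$ has $a=280801$. So
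\[
\deg X=280152\qquad\text{and}\qquad \maxdeg X\ge281234 .
\]
\end{Example}

The last assertion of Theorem C follows from the next proposition. It is the argument of Bertram, Ein and Lazarsfeld \cite{BEL}, phrased with multiplier ideals, and we claim no novelty for it.

\begin{Proposition}\label{prop:sharp}
Let $\operatorname{char}k=0$, and let $X\subset\PP^r$ be a variety of degree $d$ and codimension $e\ge1$. Suppose that $\Sing X$ is finite, or that $X$ is projectively normal and $\dim\Sing X=1$. Then $\reg X\le e(d-1)+1$.
\end{Proposition}

\begin{proof}
The second case reduces to the first by taking a general hyperplane section, as in Corollary~\ref{cor:curve}. So let $\Sing X$ be finite, and let $\mathfrak a$ be the ideal sheaf generated by $(I_X)_d$. The hypersurface cones over $X$ have degree at most $d$ and cut out $X$ scheme-theoretically away from $\Sing X$. Hence $\mathfrak a=\mc I_X$ there, and the multiplier ideal $\mc J=\mc J(\mathfrak a^e)$ also equals $\mc I_X$ there. As $X$ is reduced, $\mc J\subseteq\mc I_X$, and the quotient has finite support.

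Nadel vanishing \cite[Section 9.4]{PAG} gives $H^i(\mc J(j))=0$, and hence $H^i(\mc I_X(j))=0$, for $i>0$ and $j\ge ed-r$. Let $m=e(d-1)+1$. We get $H^i(\mc I_X(m-i))=0$ for $1\le i\le\dim X+1$. For larger $i$, this group is $H^i(\OO_{\PP^r}(m-i))=0$.
\end{proof}

\section{High syzygies with generators of large degree}\label{sec:module}

The goal of this section is a free resolution which is small for a prescribed number of steps and then needs a generator of doubly exponential degree. Constants implied by $O(\,\cdot\,)$ never depend on $n$.

\begin{Theorem}\label{thm:module}
Fix $g\ge2$. There is an integer $\delta\ge0$ such that for every even $n\ge4$ there are a standard graded polynomial ring $P$ over $k$, an ideal $\z\subset P$ generated by at least $n$ of the variables, and an exact sequence of finitely generated graded $P$-modules
\[
0\to Z\to F_g\to\cdots\to F_0\to N\to0
\]
with the following properties:
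\begin{enumerate}
\item $N$ is supported on $V(\z)$;
\item each $F_j$ is free of rank $O(n^{2g})$, with generators in degrees between $0$ and $\delta$;
\item the graded component $Z_\delta$ generates $Z$ at every prime not containing $\z$;
\item $\maxdeg Z\ge2^{2^{n-4}}$.
\end{enumerate}
\end{Theorem}

Let $\mc P=(\OO_E(-1)\boxtimes\OO_E(-1))(\Delta)$ be the Poincar\'e bundle on $E\times E$, and let $p_1,p_2$ be the projections. For $d\ge1$ set
\[
\mc V_d=p_{2*}\big(p_1^*\OO_E(d)\otimes\mc P\big).
\]
This is a vector bundle of rank $d$, with fiber $H^0(\OO_E((d-1)o+q))$ at $q$. Put $\Lambda=H^0(\OO_E(2))$, and let $[d]\colon E\to E$ be multiplication by $d$. Part (2) of the next lemma is a special case of a formula of Mukai \cite[Proposition 3.11]{Muk}.

\begin{Lemma}\label{lem:bundles}
The bundles $\mc V_d$ have the following properties.
\begin{enumerate}
\item For $d\ge3$, the multiplication map $\Lambda\otimes\mc V_d\to\mc V_{d+2}$ is surjective.
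\item $[d]^*\mc V_d\cong\OO_E(-d)^{\oplus d}$.
\item Let $\mc G=\OO_E(l)\otimes\mc V_{d_1}\otimes\cdots\otimes\mc V_{d_s}$ and $\mu=l-\sum_i1/d_i$. If $\mu<0$, then $H^0(\mc G)=0$. If $\mu>0$, then $H^1(\mc G)=0$ and $H^0(\mc G)\ne0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) On a fiber, the map is $\Lambda\otimes H^0(A)\to H^0(A\otimes\OO_E(2))$ with $\deg A=d$. By the base point free pencil trick, its cokernel embeds in $H^1(A\otimes\OO_E(-2))=0$.

(2) Let $m\colon E\times E\to E$ be the map $(p,q)\mapsto p-q$. The line bundles
\[
p_1^*\OO_E(d)\otimes(1\times[d])^*\mc P\qquad\text{and}\qquad m^*\OO_E(d)\otimes p_2^*\OO_E(-d)
\]
agree on each $E\times\{q\}$ and are trivial on $\{o\}\times E$. By the seesaw principle they are isomorphic. The automorphism $(p,q)\mapsto(p-q,q)$ shows that $p_{2*}m^*\OO_E(d)$ is trivial of rank $d$. Now apply $p_{2*}$ and flat base change.

(3) Let $d=\prod_id_i$. By (2), $[d]^*\mc G$ is a direct sum of line bundles of degree $d^2\mu$. In particular $\deg\mc G=\mu\rk\mc G$. If $\mu<0$, then $H^0(\mc G)\subseteq H^0([d]^*\mc G)=0$. If $\mu>0$, the same argument gives $H^0(\mc G^*)=0$. Then $H^1(\mc G)=0$ by Serre duality, and $h^0(\mc G)=\deg\mc G>0$.
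\end{proof}

Let $\Omega_n$ be the set of $n$-tuples $\mathbf d=(d_1,\dots,d_n)$ of odd integers $d_i\ge3$ with $\sum_i1/d_i<1$, ordered componentwise.

\begin{Lemma}\label{lem:greedy}
For $n\ge4$, the set $\Omega_n$ has a minimal element $\mathbf d$ with $d_n>2\cdot2^{2^{n-4}}$.
\end{Lemma}

\begin{proof}
Put $r_0=1$. Recursively, let $c_{j+1}$ be the least odd integer greater than $1/r_j$, and put $r_{j+1}=r_j-1/c_{j+1}>0$. Then $(c_1,c_2,c_3)=(3,3,5)$ and $r_3=2/15$. Since $c_{j+1}\le 1/r_j+2$, we have
\[
r_{j+1}\le\frac{2r_j^2}{1+2r_j}<2r_j^2 .
\]
As $2r_3<1/2$, it follows that $2r_j<2^{-2^{j-3}}$ for $j\ge3$. The tuple $(c_1,\dots,c_n)$ lies in $\Omega_n$. Let $\mathbf d$ be a minimal element of $\Omega_n$ below it. Then $1/d_n<1-\sum_{i<n}1/d_i\le r_{n-1}$, which gives the bound.
\end{proof}

\begin{Construction}\label{con:local}
Let $B=E^g$ and $\mc H=\OO_E(1)^{\boxtimes g}$, an ample line bundle on $B$. Let $P_0=\Sym(\Lambda^{\otimes g})$ and
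\[
\mc W=\bigoplus_{a\ge1}\mc W_a,\qquad \mc W_a=\mc V_{2a+1}^{\boxtimes g}.
\]
Multiplication of sections makes $\mc W$ a graded $\OO_B\otimes P_0$-module. By Lemma~\ref{lem:bundles}(1), it is generated by $\mc W_1$. Choose $\nu\ge2$ and maps $\zeta_1,\dots,\zeta_u\colon\mc H^{-\nu}\to\mc W_1$ that are jointly surjective. Let $P_1=P_0[z_1,\dots,z_u]$, with the standard grading, and set
\[
\mc M_1=(\mc H^{-\nu}\otimes P_0)\oplus\mc W .
\]
Let $z_j$ kill the second summand, and let it send the first summand to the second by the $P_0$-linear extension of $\zeta_j$. Then $\mc M_1$ is a graded $\OO_B\otimes P_1$-module. It is killed by $(z_1,\dots,z_u)^2$, and it is a quotient of $\mc H^{-\nu}\otimes P_1$.

Since $\mc H$ is ample, $\mc M_1$ has a possibly infinite resolution $\mc R_\bullet$ in which $\mc R_0=\mc H^{-\nu}\otimes P_1$ and each $\mc R_j$ is a finite direct sum of modules $\mc H^{-b}\otimes P_1(-a)$ with $b\ge\nu$ and $a\ge0$. We fix one. None of these choices involves $n$.
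\end{Construction}

The first summand of $\mc M_1$ serves only to make $\mc R_0$ have rank one. This keeps the ranks in the next proof polynomial in $n$.

\begin{proof}[Proof of Theorem~\ref{thm:module}]
Let $P=P_1^{\otimes n}$, and let $\z$ be generated by the $nu$ copies of the variables $z_j$. Taking tensor products over $\OO_B$, set
\[
\mc M=\mc H\otimes\mc M_1^{\otimes n},\qquad \mc T_\bullet=\mc H\otimes\mc R_\bullet^{\otimes n}.
\]
These are a module and a complex over $\OO_B\otimes P$. Since $\mc M_1$ and the $\mc R_j$ are flat over $\OO_B$, the complex $\mc T_\bullet$ resolves $\mc M$.

There are at most $n^j$ ways to write $j$ as an ordered sum of $n$ nonnegative integers, and each has at most $j$ nonzero parts. So for fixed $j$, the module $\mc T_j$ is a sum of $O(n^j)$ modules $\mc H^{-b}\otimes P(-a)$ with $1\le b=O(n)$ and $0\le a=O(1)$. The only nonzero cohomology group of $\mc H^{-b}$ is $H^g$, of dimension $b^g$. Therefore
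\[
F_j=H^g(B,\mc T_j)
\]
is a free $P$-module of rank $O(n^{j+g})$. Choose $\delta$, independent of $n$, to bound the degrees of the generators of $F_0,\dots,F_{g+1}$. This gives (2). Breaking $\mc T_\bullet$ into short exact sequences, and using that its terms have cohomology only in the top degree $g$, we obtain
\begin{equation}\label{eq:homology}
H_j(F_\bullet)\cong H^{g-j}(B,\mc M)
\end{equation}
as graded $P$-modules.

\medskip
\noindent{\bf Claim.} $H^i(B,\mc M)=0$ for $0<i<g$, and $K=H^0(B,\mc M)$ has a minimal generator of degree at least $2^{2^{n-4}}$.

\medskip
{\em Proof of Claim.} As an $\OO_B$-module, $\mc M$ is a direct sum of bundles $\mc G^{\boxtimes g}$, where
\[
\mc G=\OO_E\big(1-\nu(n-s)\big)\otimes\mc V_{d_1}\otimes\cdots\otimes\mc V_{d_s},
\]
with $0\le s\le n$ and with odd $d_i\ge3$. Let $\mu$ be as in Lemma~\ref{lem:bundles}(3). If $s<n$, then $\mu\le1-\nu<0$. If $s=n$, then $\mu=1-\sum_i1/d_i$. In that case $\mu\prod_id_i$ is an odd integer minus a sum of $n$ odd integers. As $n$ is even, $\mu\ne0$. So each $\mc G$ has cohomology in only one degree, and by the K\"unneth formula $\mc G^{\boxtimes g}$ has cohomology only in degree $0$ or only in degree $g$. This proves the first assertion.

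It also shows that $K=\bigoplus_{\mathbf d\in\Omega_n}K_{\mathbf d}$, where $K_{\mathbf d}$ is the space of sections of the summand with $s=n$ indexed by $\mathbf d$. Each $K_{\mathbf d}$ is nonzero and lies in degree $\sum_i(d_i-1)/2$. The ideal $\z$ kills $K$, and the variables of the $i$-th copy of $P_0$ raise $d_i$ by $2$. So if $\mathbf d$ is minimal in $\Omega_n$, the nonzero elements of $K_{\mathbf d}$ are minimal generators of $K$. Lemma~\ref{lem:greedy} now proves the Claim.

\medskip
Set $N=H_0(F_\bullet)$ and $Z=\ker(F_g\to F_{g-1})$. By \eqref{eq:homology} and the Claim, the sequence in the theorem is exact, and so is
\[
F_{g+1}\to Z\to K\to0 .
\]
Thus (4) holds. The square of each variable in $\z$ kills $\mc M$, and hence kills $N=H^g(B,\mc M)$. This gives (1). Finally, at a prime not containing $\z$ we have $K=0$, so $Z$ is generated there by elements of degree at most $\delta$. Some variable is a unit at that prime, and multiplying by its powers gives (3).
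\end{proof}

\section{Singular locus of large codimension}\label{sec:main}

We now build a prime ideal that maps onto $Z$. Away from $V(\z)$ the module $Z$ is locally free, so the singularities there can be read off from generic matrices. Along $V(\z)$, which has large codimension, we only need to control depth.

\begin{Notation}\label{not:U}
Fix $e,g\ge2$. Let $n$ be even and large in terms of $e$, $g$ and $\delta$, and take the data of Theorem~\ref{thm:module}. After adding at most $n+1$ copies of $P$ to both $Z$ and $F_g$, we may assume that $r=\rk Z$ is odd and $r>n$. Fix a basis $\{v_\alpha\}$ of $Z_\delta$.

Let $T$ be a polynomial ring over $P$ in finitely many new variables of degree one, to be specified in each construction. Set $U=\Spec T\setminus V(\z T)$ and $\OO=\OO_U$. Let $\mc Z$ and $\mc F_j$ be the sheaves on $U$ defined by $Z\otimes_PT$ and $F_j\otimes_PT$. Sheaves on $U$ are graded, that is, $\mathbb G_m$-equivariant, and $\mc G(a)$ denotes a shift of grading. We write $H^i(\mc G)$ for $H^i(U,\mc G)$, and $D_j$ for the $j$-th divided power.
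\end{Notation}

\begin{Lemma}\label{lem:coh}
With this notation, the following hold.
\begin{enumerate}
\item $\mc Z$ is a vector bundle generated by the $v_\alpha$, and $\det\mc Z\cong\OO(-\sigma)$ with $|\sigma|=O(n^{2g})$.
\item $H^0(\OO)=T$, $H^0(\mc Z)=Z\otimes_PT$, and $H^i(\mc Z)=0$ for $0<i<g$.
\item $H^i(D_j\mc Z^*)=0$ for $j\ge0$ and $0<i<n-1-jg$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The sequence $0\to\mc Z\to\mc F_g\to\cdots\to\mc F_0\to0$ is exact on $U$, hence locally split. Together with Theorem~\ref{thm:module}(2),(3), this gives (1).

Since $\z$ is generated by at least $n$ variables, $H^0(\OO)=T$ and $H^i(\OO)=0$ for $0<i<n-1$. So for $i<g$, the group $H^i(\mc Z)$ is the homology of $0\to F_g\otimes T\to\cdots\to F_0\otimes T$ at $F_{g-i}\otimes T$. This gives (2).

For (3), dualize to get exact sequences of vector bundles
\[
0\to\mc G_{l+1}\to\mc F_{g-l}^*\to\mc G_l\to0\qquad(0\le l<g),
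\]
with $\mc G_0=\mc Z^*$ and $\mc G_g=\mc F_0^*$. Give a tensor product $\mc G=\bigotimes_sD_{j_s}\mc G_{l_s}$ the weight $w=\sum_sj_s(g-l_s)$. We show by induction on $w$ that $H^i(\mc G)=0$ for $0<i<n-1-w$.

If $w=0$, then $\mc G$ is free. Otherwise $\mc G=D_j\mc G_l\otimes\mc G'$ with $j\ge1$ and $l<g$. The kernel of the surjection $D_j\mc F_{g-l}^*\to D_j\mc G_l$ has a filtration with quotients $D_a\mc G_{l+1}\otimes D_{j-a}\mc G_l$, for $1\le a\le j$. Hence $\mc G$ is a quotient of a sum of shifts of $\mc G'$ by a subbundle filtered by tensor products of weight less than $w$. The weight of $\mc G'$ is also less than $w$. The long exact sequence completes the induction.
\end{proof}

\begin{Lemma}\label{lem:chase}
Let $0\to\mc E_l\to\cdots\to\mc E_1\to\mc E_0\to\mc G\to0$ be exact on $U$, with $l\le e$. Suppose that each $\mc E_j$ with $j\ge1$ is a finite direct sum of shifts of bundles $D_a\mc Z^*$ with $0\le a\le e$. Then
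\[
H^0(\mc G)=\coker\big(H^0(\mc E_1)\to H^0(\mc E_0)\big),\qquad H^i(\mc G)=H^i(\mc E_0)\ \text{ for }0<i<g.
\]
\end{Lemma}

\begin{proof}
As $n$ is large, Lemma~\ref{lem:coh}(3) gives $H^i(\mc E_j)=0$ for $j\ge1$ and $0<i\le g+e$. Let $\mc K_j$ be the image of $\mc E_j\to\mc E_{j-1}$. By descending induction on $j\ge1$, we get $H^i(\mc K_j)=0$ for $0<i\le g+j$. The cases $j=1$ and $j=2$ give the lemma.
\end{proof}

\begin{Proposition}\label{prop:transfer}
Let $Y\subset U$ be an integral Cohen--Macaulay closed subscheme of codimension $e$, whose ideal sheaf $\mc I$ is generated by forms of degree $t$. Suppose that $H^i(\mc I)=0$ for $0<i<g$. Put $\p=H^0(\mc I)$ and $R=T/\p$. Then $\p$ is a homogeneous prime of height $e$, and
\begin{enumerate}
\item $Y$ is open in $\Spec R$, and its complement has codimension at least $n-e$;
\item $R$ satisfies $(S_g)$;
\item $\deg\Proj R\le t^e$.
\end{enumerate}
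\end{Proposition}

\begin{proof}
The ideal $\p$ defines the closure of $Y$ in $\Spec T$, and $V(\z T)$ has codimension at least $n$ in $\Spec T$. This gives the first assertion and (1).

Since $\p=H^0(\mc I)$, the hypothesis says that $H^i_\z(\p)=0$ for $i\le g$. Also $H^i_\z(T)=0$ for $i<n$. Hence $H^i_\z(R)=0$ for $i<g$, and $R$ has depth at least $g$ at every prime containing $\z R$. At all other primes $R$ is Cohen--Macaulay. This gives (2).

Take $e$ general linear combinations of the given forms of degree $t$. Their zero set in $U\setminus Y$ has pure codimension $e$ or is empty. So $\Proj R$ is an irreducible component of an intersection of $e$ hypersurfaces of degree $t$. The degrees of the components of such an intersection sum to at most $t^e$ \cite[Example 8.4.2]{Fu}, which gives (3).
\end{proof}

\begin{Construction}\label{con:det}
Set $c=e-1$ and $m=r+c-1$. Let $T=P[y_{\alpha j},w_J]$, where $1\le j\le m$ and $J$ runs over the subsets of $\{1,\dots,m\}$ of size $r-1$. The sections $\psi_j=\sum_\alpha y_{\alpha j}v_\alpha$ define a map
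\[
\psi\colon\OO(-\delta-1)^m\to\mc Z .
\]
Let $\mc Q=\coker\psi$, and let $A\subset U$ be defined by the $r\times r$ minors of $\psi$. Through $\det\mc Z\cong\OO(-\sigma)$, these minors are forms of degree $t=r(\delta+1)-\sigma$. Write $\psi_J=\bigwedge_{j\in J}\psi_j$, and define
\[
\theta\colon\mc Z(\delta-t)\to\OO,\qquad \theta(v)=\sum_Jw_J\;v\wedge\psi_J .
\]
Let $Y\subset U$ be the subscheme with ideal sheaf $\mc I=\mc I_A+\im\theta$. This sheaf is generated by the minors and the $\theta(v_\alpha)$, all of which are forms of degree $t$.
\end{Construction}

The $v_\alpha$ generate $\mc Z$. So, locally over $\Spec P\setminus V(\z)$, a linear change of the variables $y_{\alpha j}$ turns $\psi$ into an $r\times m$ matrix of indeterminates. We may therefore use the following standard facts on generic matrices; see \cite{BV} and \cite[Theorem A2.10]{E}.

The scheme $A$ is integral of codimension $c$. The locus $\Sigma$ where $\rk\psi\le r-2$ is irreducible of codimension $2(c+1)=2e$ in $U$, and $A\setminus\Sigma$ is smooth. The Eagon--Northcott and Buchsbaum--Rim complexes
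\begin{gather}
0\to\mc E_c\to\cdots\to\mc E_2\to\mc E_1\to\mc I_A\to0,\label{eq:EN}\\
0\to\mc E'_c\to\cdots\to\mc E'_2\to\OO(-\delta-1)^m\xrightarrow{\ \psi\ }\mc Z\to\mc Q\to0\label{eq:BR}
\end{gather}
are exact. Since $\det\mc Z$ is free, $\mc E_j$ is a sum of shifts of $D_{j-1}\mc Z^*$, and $\mc E_j'$ is a sum of shifts of $D_{j-2}\mc Z^*$. Thus $\mc Z$ itself occurs only once, and every other term is covered by Lemma~\ref{lem:coh}(3).

\begin{Proposition}\label{prop:sing}
The scheme $Y$ is integral and Cohen--Macaulay of codimension $e$, and $\mc I/\mc I_A\cong\mc Q(\delta-t)$. The set $\Sigma$ has codimension $e$ in $Y$ and contains $\Sing Y$. If $e\ge3$, then $\Sing Y=\Sigma$.
\end{Proposition}

\begin{proof}
Each $\theta(\psi_j)$ lies in $\mc I_A$. So $\theta$ induces a map $\bar\theta\colon\mc Q(\delta-t)\to\OO_A$, with cokernel $\OO_Y$.

On $A\setminus\Sigma$ the sheaf $\mc Q$ is a line bundle. In a local trivialization that does not involve the $w_J$, the map $\bar\theta$ is multiplication by $\sum_Ja_Jw_J$, with functions $a_J$ that do not involve the $w_J$. At each point some $\psi_J$ is nonzero, and then so is $a_J$. Hence $Y\setminus\Sigma$ is a vector bundle over the smooth variety $(A\setminus\Sigma)\cap\{w=0\}$. It is therefore smooth and irreducible, of codimension $e$ in $U$. All the $\psi_J$ vanish on $\Sigma$, so $\Sigma\subset Y$.

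By \eqref{eq:BR}, the sheaf $\mc Q$ has local projective dimension at most $c$. So its only associated point is the generic point of $A$, and $\bar\theta$ is injective. This gives the isomorphism in the statement. It also shows that $\OO_Y$ has local projective dimension at most $c+1=e$. Thus $Y$ is Cohen--Macaulay of pure codimension $e$, and none of its associated points lies in $\Sigma$. It follows that $Y$ is integral.

At a point where $\rk\psi=r-2$, the $r\times r$ minors vanish to order at least two, and $\mc I/\mc I_A$ is generated by two elements. So the tangent space of $Y$ has codimension at most $2$ in that of $U$. If $e\ge3$, then $Y$ is singular at such points, and they are dense in $\Sigma$.
\end{proof}

\begin{Theorem}\label{thm:main}
In Construction~\ref{con:det}, put $\p=H^0(\mc I)$, $R=T/\p$ and $X=\Proj R$. Then $X$ is a nondegenerate variety of codimension $e$, the ring $R$ satisfies $(R_{e-1})$ and $(S_g)$, and
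\[
n\le\deg X=O(n^{2eg}),\qquad \maxdeg X\ge2^{2^{n-5}} .
\]
If $e\ge3$, then $\codim_X(\Sing X)=e$.
\end{Theorem}

\begin{proof}
Apply Lemmas~\ref{lem:coh} and~\ref{lem:chase} to \eqref{eq:EN} and \eqref{eq:BR}. We get $H^i(\mc I_A)=H^i(\mc Q)=0$ for $0<i<g$, and
\[
H^0(\mc Q)=(Z\otimes_PT)/(\psi_1,\dots,\psi_m).
\]
Proposition~\ref{prop:sing} gives an exact sequence $0\to\mc I_A\to\mc I\to\mc Q(\delta-t)\to0$. Hence $H^i(\mc I)=0$ for $0<i<g$, and Proposition~\ref{prop:transfer} applies. So $R$ satisfies $(S_g)$, and $\deg X\le t^e=O(n^{2eg})$. Since $n-e>e$, the assertions about $(R_{e-1})$ and $\Sing X$ follow from Propositions~\ref{prop:transfer}(1) and~\ref{prop:sing}.

As $H^1(\mc I_A)=0$, the ideal $\p$ maps onto $H^0(\mc Q)(\delta-t)$. Setting the variables $y_{\alpha j}$ and $w_J$ equal to zero maps this module onto $Z(\delta-t)$. Since $t>0$ and $n$ is large,
\[
\maxdeg\p\ge\maxdeg Z+t-\delta\ge2^{2^{n-4}}-\delta\ge2^{2^{n-5}} .
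\]

Let $\mathfrak y$ be the ideal generated by the $y_{\alpha j}$. The given generators of $\mc I$ lie in $\mathfrak y^{r-1}$, and the variables in $\z$ are nonzerodivisors modulo $\mathfrak y^{r-1}$. Therefore $\p\subseteq\mathfrak y^{r-1}$, and $X$ lies on no hypersurface of degree less than $r-1$. So $X$ is nondegenerate. Since $X$ lies on a hypersurface of degree at most $\deg X$, we also get $\deg X\ge r-1\ge n$.
\end{proof}

\begin{Remark}
One expects that the codimension must grow with the Serre condition, as it does in Theorem~\ref{thm:main}. In characteristic zero, Hartshorne's conjecture, applied to a general linear section of dimension $2e+1$, predicts that a variety of codimension $e$ and dimension greater than $2e$ satisfying $(R_{2e+1})$ is a complete intersection.
\end{Remark}

\section{Application: Factorial counterexamples}\label{sec:UFD}

We keep Notation~\ref{not:U}, now with $e=3$, and write $r=2\rho+1$. Replacing the generic matrix by a generic alternating matrix makes the class group vanish.

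\begin{Construction}\label{con:pf}
Let $T=P[y_{\alpha\beta}\mid\alpha<\beta]$ and
\[
\omega=\sum_{\alpha<\beta}y_{\alpha\beta}\,v_\alpha\wedge v_\beta\in H^0({\textstyle\bigwedge^2}\mc Z).
\]
In a local basis of $\mc Z$, the coefficients of the divided power $\omega^{(j)}$ are the Pfaffians of size $2j$ of the matrix of $\omega$. Put $t=\delta+\rho(2\delta+1)-\sigma$. Let $\mc I\subset\OO$ be the image of the map
\[
\mc Z(\delta-t)\to\OO,\qquad v\mapsto v\wedge\omega^{(\rho)},
\]
and let $Y\subset U$ be the subscheme it defines. The sheaf $\mc I$ is generated by the images of the $v_\alpha$, which are forms of degree $t$.
\end{Construction}

\begin{Theorem}\label{thm:UFD}
In Construction~\ref{con:pf}, put $\p=H^0(\mc I)$, $R=T/\p$ and $X=\Proj R$. Then $X$ is a nondegenerate variety of codimension $3$, the ring $R$ is factorial and satisfies $(R_6)$ and $(S_g)$, and
\[
n/2\le\deg X=O(n^{6g}),\qquad \maxdeg X\ge2^{2^{n-5}} .
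\]
\end{Theorem}

\begin{proof}
Let $U_0=\Spec P\setminus V(\z)$, and let $\mc Z_0$ be the bundle on $U_0$ defined by $Z$. The $v_\alpha\wedge v_\beta$ generate $\bigwedge^2\mc Z_0$. So, locally over $U_0$, a linear change of variables turns $\omega$ into a generic alternating matrix of size $r$. By Buchsbaum and Eisenbud \cite{BE}, the scheme $Y$ is Cohen--Macaulay of codimension $3$, and there is an exact sequence
\begin{equation}\label{eq:pf}
0\to\OO(a)\to\mc Z^*(b)\xrightarrow{\ \omega\ }\mc Z(\delta-t)\to\mc I\to0
\end{equation}
for suitable shifts $a$ and $b$.

The locus $\Sigma$ where $\rk\omega\le2\rho-4$ has codimension $\binom52=10$ in $U$. Near a point of $Y^\circ=Y\setminus\Sigma$, the matrix of $\omega$ splits into an invertible block and an alternating $3\times3$ block. The three entries of the latter are part of a system of coordinates and generate $\mc I$. Hence $Y^\circ$ is smooth, and on $Y^\circ$ the image of $\omega$ is a subbundle of rank $2\rho-2$.

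Let $G\to U_0$ be the Grassmann bundle of subspaces of rank $2\rho-2$ in $\mc Z_0$, with tautological subbundle $\mc S$. Let $V\subset G\times\bigwedge^2Z_\delta$ be the preimage of $\bigwedge^2\mc S$ under the surjection onto the pullback of $\bigwedge^2\mc Z_0$. It is a vector bundle over $G$. Recording the image of $\omega$ identifies $Y^\circ$ with the open subset of $V$ on which the section $\omega^{(\rho-1)}$ of $\det\mc S$ does not vanish. In particular, $Y^\circ$ is irreducible. As $Y$ is Cohen--Macaulay and $\Sigma$ has codimension $7$ in $Y$, the scheme $Y$ is integral.

Since $\Pic U_0=0$, the group $\Pic V=\Pic G$ is generated by $\det\mc S$. It maps onto $\Pic Y^\circ$ because $V$ is smooth, and $\det\mc S$ is trivial on $Y^\circ$. So $\Pic Y^\circ=0$.

Lemmas~\ref{lem:coh} and~\ref{lem:chase}, applied to \eqref{eq:pf}, give $H^i(\mc I)=0$ for $0<i<g$. By Proposition~\ref{prop:transfer}, the ring $R$ satisfies $(S_g)$, we have $\deg X\le t^3=O(n^{6g})$, and the complement of $Y^\circ$ in $\Spec R$ has codimension at least $7$. Hence $R$ satisfies $(R_6)$ and is normal, with class group $\Pic Y^\circ=0$. So $R$ is factorial.

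The same lemmas identify $\p$ with the quotient of $(Z\otimes_PT)(\delta-t)$ by the elements
\[
\sum_{\alpha<\beta}y_{\alpha\beta}\big(\varphi(v_\alpha)v_\beta-\varphi(v_\beta)v_\alpha\big),\qquad\varphi\in H^0(\mc Z^*).
\]
Here $\varphi(v_\alpha)\in H^0(\OO)=T$, so these elements vanish when the $y_{\alpha\beta}$ are set equal to zero. Thus $\p$ maps onto $Z(\delta-t)$. Moreover, the generators of $\mc I$ have degree $\rho\ge n/2$ in the $y_{\alpha\beta}$. The bound on $\maxdeg X$, the nondegeneracy of $X$ and the lower bound on $\deg X$ now follow exactly as in the proof of Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{AAAAA}

\bibitem{BEL} A. Bertram, L. Ein, and R. Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc., {\bf 4}, (1991), 587--602.

\bibitem{BV} W. Bruns and U. Vetter, \emph{Determinantal Rings}, Lecture Notes in Math., {\bf 1327}, Springer-Verlag, 1988.

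\bibitem{BE} D. Buchsbaum and D. Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math., {\bf 99}, (1977), 447--485.

\bibitem{CCMPV} G. Caviglia, M. Chardin, J. McCullough, I. Peeva, and M. Varbaro, \emph{Regularity of prime ideals}, Math. Z., {\bf 291}, (2019), 421--435.

\bibitem{Choe} J. Choe, \emph{Castelnuovo--Mumford regularity of unprojections and the Eisenbud--Goto regularity conjecture}, arXiv:2206.06151.

\bibitem{E} D. Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry}, Graduate Texts in Math., {\bf 150}, Springer-Verlag, 1995.

\bibitem{EG} D. Eisenbud and S. Goto, \emph{Linear free resolutions and minimal multiplicity}, J. Algebra, {\bf 88}, (1984), 89--133.

\bibitem{ES} D. Eisenbud and F.-O. Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc., {\bf 22}, (2009), 859--888.

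\bibitem{EvG} E. G. Evans and P. Griffith, \emph{Syzygies}, London Math. Soc. Lecture Note Ser., {\bf 106}, Cambridge University Press, 1985.

\bibitem{Fl} H. Flenner, \emph{Die S\"atze von Bertini f\"ur lokale Ringe}, Math. Ann., {\bf 229}, (1977), 97--111.

\bibitem{Fu} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer-Verlag, 1998.

\bibitem{GLP} L. Gruson, R. Lazarsfeld, and C. Peskine, \emph{On a theorem of Castelnuovo, and the equations defining space curves}, Invent. Math., {\bf 72}, (1983), 491--506.

\bibitem{HK} J. I. Han and S. Kwak, \emph{Surface counterexamples to the Eisenbud--Goto conjecture}, arXiv:2210.07174.

\bibitem{KP} S. Kwak and J. Park, \emph{A bound for Castelnuovo--Mumford regularity by double point divisors}, arXiv:1406.7404.

\bibitem{Laz} R. Lazarsfeld, \emph{A sharp Castelnuovo bound for smooth surfaces}, Duke Math. J., {\bf 55}, (1987).

\bibitem{PAG} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer-Verlag, 2004.

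\bibitem{MMM} P. Mantero, J. McCullough, and L. E. Miller, \emph{Singularities of Rees-like algebras}, arXiv:1903.00973.

\bibitem{Mc} J. McCullough, \emph{Prime ideals and three-generated ideals with large regularity}, arXiv:2305.06532.

\bibitem{MP} J. McCullough and I. Peeva, \emph{Counterexamples to the Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc., {\bf 31}, (2018), 473--496.

\bibitem{MP2} J. McCullough and I. Peeva, \emph{The Regularity Conjecture for prime ideals in polynomial rings}, EMS Surv. Math. Sci., {\bf 7}, (2020), 173--206.

\bibitem{MPS} J. Moraga, J. Park, and L. Song, \emph{Regularity of structure sheaves of varieties with isolated singularities}, arXiv:1808.09713.

\bibitem{Muk} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J., {\bf 81}, (1981), 153--175.

\bibitem{Mum} D. Mumford, \emph{Abelian Varieties}, Oxford University Press, 1970.

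\bibitem{Ul} B. Ullery, \emph{Designer ideals with high Castelnuovo--Mumford regularity}, arXiv:1305.5966.

\end{thebibliography}
\end{document}
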